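\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{problem}{Open problem}

\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\fun}{fun}
\DeclareMathOperator{\block}{block}
\DeclareMathOperator{\herdisc}{herdisc}

\title{Graph functionality, adjacency labels and energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The functionality of a graph is the least $k$ such that every induced subgraph has a vertex whose adjacencies are a Boolean function of the adjacencies of at most $k$ other vertices. Alecu, Atminas and Lozin asked how this parameter is related to implicit representation. We prove that $n$-vertex graphs of bounded functionality have adjacency labels of $2^{O(\sqrt{\log n})}$ bits. The earlier bounds were polynomial in $n$, even for the smaller family of graphs of bounded symmetric difference. More generally, every hereditary class of functionality $n^{o(1)}$ has labels of $n^{o(1)}$ bits. We also show that on this scale functionality is tied to the spectrum. A hereditary class has energy $n^{1+o(1)}$ if and only if its Boolean combinations have functionality $n^{o(1)}$, and if and only if its adjacency matrices are signed sums of $n^{o(1)}$ blocky matrices.
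\end{abstract}

\section{Introduction}

Throughout the paper, $G=(V,E)$ is a simple graph with $n\ge 2$ vertices and $A=A_G$ is its adjacency matrix. Following Alecu, Atminas and Lozin \cite{AAL}, we call a vertex $y$ a {\it function} of vertices $x_1,\ldots,x_k\ne y$ if, for some Boolean function $f$,
$$A(y,z)=f(A(x_1,z),\ldots,A(x_k,z))\qquad\text{for all } z\notin\{y,x_1,\ldots,x_k\}.$$
The {\it functionality} $\fun(G)$ is the least $k$ such that, in every non-empty induced subgraph of $G$, some vertex is a function of at most $k$ others. It is bounded for graphs of bounded degeneracy, clique-width or twin-width, and for permutation graphs, line graphs and interval graphs \cite{AAL,boxes}.

The parameter comes from graph coding. A graph of bounded functionality can be dismantled one vertex at a time, at a cost of $O(\log n)$ bits per vertex \cite{ACLZ}. This code is not local, since reading one adjacency may require unwinding all of it. A class has {\it labels of $s(n)$ bits} if the vertices of each of its $n$-vertex graphs can be given binary words of length at most $s(n)$ so that one decoder, depending only on the class and on $n$, determines the adjacency of two vertices from their two words. Labels of $O(\log n)$ bits are called an {\it implicit representation} \cite{KNR}. A short global code does not guarantee short labels: Hatami and Hatami \cite{HH} found hereditary classes with $2^{O(n\log n)}$ graphs on $n$ vertices that need labels of $n^{1/2-\varepsilon}$ bits.

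The relationship between functionality and implicit representation was raised in \cite[Open problem 2]{AAL} and again in \cite{AAALZ}. To the best of our knowledge, the best published bound for bounded functionality is Alon's general bound $O(n^{1-c}\log n)$, where $c>0$ depends on the class \cite{Alon}. For graphs of bounded symmetric difference, where every induced subgraph has two near-twins, Bonnet, Duron, Sylvester and Zamaraev \cite{BDSZ} obtained $O(\sqrt n\log^3 n)$. These bounds leave room for bounded functionality to behave as badly as the examples of \cite{HH}. In Section~\ref{sec:labels} we show that it does not: labels of $2^{O(\sqrt{\log n})}$ bits suffice (Theorem~\ref{thm:labels}). The same theorem gives labels of $n^{o(1)}$ bits for every hereditary class of functionality $n^{o(1)}$.

It is then natural to ask which classes have functionality $n^{o(1)}$. The {\it energy} of a graph is the sum of the absolute values of its eigenvalues. In Section~\ref{sec:small} we prove that every hereditary class of energy $n^{1+o(1)}$ has functionality $n^{o(1)}$. This applies, for instance, to graphs of bounded boxicity, where functionality is known to be unbounded \cite{boxes}. In Section~\ref{sec:large} we prove a converse: if the energy is not $n^{1+o(1)}$, then combining two graphs of the class already produces polynomially large functionality.

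The resulting characterization (Theorem~\ref{thm:main}) also bears on a question about matrices. It was conjectured in \cite{HHH} that 0/1 matrices of bounded $\gamma_2$-norm are signed sums of boundedly many blocky matrices (both notions are defined below). Goh and Hatami \cite{GH} showed that $2^{O(\gamma_2^7)}\log^2 n$ summands suffice, and the conjecture was recently settled in \cite{BGHJN}. We show that in a hereditary class the same statement holds with ``bounded'' replaced by $n^{o(1)}$ on both sides. Section~\ref{sec:conclusion} lists the questions that we leave open. The remainder of this section collects notation and known facts.

\medskip
Logarithms are binary unless written $\ln$. A class is {\it hereditary} if it is closed under taking induced subgraphs. We say that a parameter is $n^{c+o(1)}$ in a class if it is $O(n^{c+\varepsilon})$ for every $\varepsilon>0$, so this is always an upper bound. For a class $\X$, we denote by $\X^{(p)}$ the class of graphs $H$ for which there are graphs $G_1,\ldots,G_p\in\X$, maps $\phi_i:V(H)\to V(G_i)$ and a Boolean function $f$ such that
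$$A_H(u,v)=f\big(A_{G_1}(\phi_1u,\phi_1v),\ldots,A_{G_p}(\phi_pu,\phi_pv)\big)\qquad\text{for all }u\ne v.$$
We call these graphs {\it Boolean combinations} of $\X$. The maps need not be injective. The class $\X^{(p)}$ is hereditary and contains $\X$.

The {\it trace} of a vertex $v$ on a set $Y\subseteq V$ is $N(v)\cap Y$. The {\it VC-dimension} of a set family is the largest size of a set all of whose subsets arise by intersecting it with members of the family. The VC-dimension of $G$ is that of $\{N(v):v\in V\}$. (Using closed neighbourhoods, as in \cite{AAL}, does not affect boundedness.) For a family of VC-dimension at most $d$, where $d\ge1$, we use two standard facts.
\begin{itemize}
\item[(V1)] The family has at most $(q+1)^d$ different intersections with any $q$-set (the Sauer--Shelah lemma). Consequently, Boolean combinations of boundedly many of its members form a family of bounded VC-dimension.
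\item[(V2)] If $\mu$ is a probability measure and $K\ge1$, then a subfamily with $\mu(F\sd F')>1/K$ for all distinct $F,F'$ has at most $(30K)^d$ members (Haussler \cite{Haussler}).
\end{itemize}
We also use the Chernoff bound $\Pr[\xi\le(1-a)\mathbb E\xi]\le e^{-a^2\mathbb E\xi/2}$ for a sum $\xi$ of independent 0/1 variables, and the Harris inequality: if the elements of a random set are chosen independently, then conditioning on a decreasing event cannot raise the probability of an increasing event.

For a real matrix $M$, we write $\|M\|$, $\|M\|_F$ and $\|M\|_\tr$ for its operator, Frobenius and trace norms. Thus the energy of $G$ is $\|A\|_\tr$. A 0/1 matrix is {\it blocky} if its ones form a (possibly empty) union of rectangles, no two of which share a row or a column. We denote by $\block(M)$ the least number of terms in an expression $M=\sum\pm B_i$ with all $B_i$ blocky. The {\it hereditary discrepancy} $\herdisc(M)$ is the maximum, over submatrices $M'$, of the minimum of $\|M'x\|_\infty$ over $\pm1$ vectors $x$. Finally, $\gamma_2(M)$ is the minimum of $\max_{i,j}\|a_i\|\,\|b_j\|$ over all representations $M_{ij}=\langle a_i,b_j\rangle$ by Euclidean vectors. For a set family, $\gamma_2$ refers to the incidence matrix. We need the following properties, for which we refer to \cite{MNT}.
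\begin{itemize}
\item[(G1)] $\gamma_2$ is a norm. It does not increase when rows or columns are deleted or repeated, it is submultiplicative under entrywise products, and it is at most 1 on blocky matrices.
\item[(G2)] For unit vectors $x,y$, the matrix $(x_iM_{ij}y_j)$ has trace norm at most $\gamma_2(M)$.
\item[(G3)] For an $n\times n$ matrix $M$, both $\herdisc(M)$ and $\max|\det B|^{1/q}$ are within a factor $O(\log n)$ of $\gamma_2(M)$. The maximum is over all $q$ and all $q\times q$ submatrices $B$.
\end{itemize}

\section{Graphs of small functionality}
\label{sec:labels}

A {\it $k$-rule} in $G$ is a pair $\rho=(X,f)$, where $X$ is a set of at most $k$ vertices and $f$ assigns 0 or 1 to each trace on $X$ that occurs in $G$. We write $\rho(v)=f(N(v)\cap X)$ and say that $\rho$ is {\it based in} any set containing $X$. For $k\ge1$ and a graph of VC-dimension at most $d$, put
$$\pi=\min\{2^k,(k+1)^d\},\qquad r=\lceil (k+1)\log(n+1)\rceil+\pi+2.$$
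There are at most $(n+1)^k2^\pi$ different $k$-rules, and hence
\begin{equation}\label{eq:count}
\text{there are fewer than $2^{r-2}$ pairs consisting of a vertex and a $k$-rule.}
\end{equation}

The definition of functionality removes one vertex at a time and makes no errors. We first show that, if few errors are allowed, all vertices can be expressed through one small set. A short chain of such sets will then give the labels.

\subsection{Approximating all vertices at once}

The proof of the next lemma applies the definition of functionality to an $\varepsilon$-net in the sense of Haussler and Welzl \cite{HW}. The main point is that a random sample remains a net after we delete those of its vertices that the rest of the sample already approximates.

\begin{lemma}\label{lem:approx}
Let $\fun(G)\le k$ and $\Lambda=40(k+1)r$. Let $w$ be a non-negative weight function on $V$ of total weight at most $m$. Then there are a linear order $<$ on $V$, a set $S$ with $|S|\le\Lambda m$, and $k$-rules $\rho_u$ based in $S$ such that, for every $u\in V$,
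$$w\big(\{v>u:\rho_u(v)\ne A(u,v)\}\big)\le\Lambda.$$
\end{lemma}

\begin{proof}
There are at most $m$ vertices of weight greater than 1. We place them first in the order and include them in $S$. Each such vertex $u$ has an exact rule based in $\{u\}$. The other vertices will be placed in batches. Put $\lambda=32(k+1)r$, and let $T$ be a random set containing each $v\in V$ independently with probability $\min\{1,w(v)\}$.

Let $W$ be the set of vertices not yet placed. For $u\in W$ and a $k$-rule $\rho=(X,f)$, let
$$Q(u,\rho)=\{v\in W\setminus(X\cup\{u\}):\rho(v)\ne A(u,v)\}.$$
We say that a set $Y$ {\it explains} $u$ if $w(Q(u,\rho))<\lambda$ for some $k$-rule $\rho$ based in $Y\setminus\{u\}$. For $J\subseteq V$, let $D_J$ be the set of vertices $u\in W$ that $T\cup J$ explains with probability at least $1/8$. We claim that
\begin{equation}\label{eq:batch}
\text{if $w(W)\ge\lambda$, then $w(D_J)\ge1$ for some $J$ with $|J|\le(k+1)r$.}
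\end{equation}
Suppose that this fails. Call $u\in W$ {\it lost} if $u\in T$ and $T$ explains $u$. This is an increasing event.

\medskip
{\it Step} 1: We show that a fixed set $Q\subseteq W$ with $w(Q)\ge\lambda$ contains, with probability at least $1-2^{1-r}$, a vertex of $T$ that is not lost.

Let $Z_i$ be the number of sequences of $i$ distinct lost vertices in $Q$. Fix distinct $u_1,\ldots,u_i\in Q$, where $0\le i<r$. They are all lost if and only if $T$ contains one of certain sets $J_1,J_2,\ldots$, each of size at most $(k+1)i$. Condition on the event that $J=J_s$ is the first of these sets contained in $T$. Given $J\subseteq T$, the remaining condition is decreasing. By the Harris inequality, a vertex $u\in Q\setminus J$ is therefore lost with conditional probability at most $w(u)\Pr[T\cup J\text{ explains }u]$. Hence the conditional expected number of lost vertices in $Q$ is at most
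$$|J|+w(D_J)+w(Q)/8\le (k+1)r+1+w(Q)/8\le w(Q)/4.$$
Summing over $s$ and over the sequences gives $\mathbb EZ_{i+1}\le (w(Q)/4)\,\mathbb EZ_i$. Thus $\mathbb EZ_r\le(w(Q)/4)^r$.

By the Chernoff bound, $|T\cap Q|\ge 3w(Q)/4$ except with probability $e^{-\lambda/32}\le2^{-r}$. If this inequality holds and all of $T\cap Q$ is lost, then $Z_r\ge(3w(Q)/4-r)^r\ge(w(Q)/2)^r$. By Markov's inequality, the latter has probability at most $2^{-r}$.

\medskip
{\it Step} 2: Let $T'$ be the set of vertices of $T\cap W$ that are not lost. By Step 1 and (\ref{eq:count}), there is an outcome in which $T'$ meets $W$ and every set $Q(u,\rho)$ of weight at least $\lambda$. In the graph $G[T']$, some vertex $u$ is a function of at most $k$ others. The corresponding rule $\rho$ is based in $T'\setminus\{u\}$, and $Q(u,\rho)$ is disjoint from $T'$. Hence $w(Q(u,\rho))<\lambda$, so $u$ is lost. This contradiction proves (\ref{eq:batch}).

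\medskip
{\it Step} 3: While $w(W)\ge\lambda$, take $J$ as in (\ref{eq:batch}), add $J$ to $S$, and place the vertices of $D_J$ next in the order. This happens at most $m$ times. Then place the remaining vertices and give them the zero rule; their total weight is less than $\lambda$.

Finally, add to $S$ the union of $8r$ independent copies of $T$. A vertex from a batch $D_J$ is explained by $S$, with respect to the set $W$ at the time of its batch, except with probability $(7/8)^{8r}<1/(4n)$. The union has size at most $16rm$ with probability at least $1/2$. So we can choose it so that all these vertices are explained and
$$|S|\le m+(k+1)rm+16rm\le\Lambda m.$$
If $\rho=(X,f)$ is the rule explaining $u$, then its errors on later vertices lie in $Q(u,\rho)\cup(X\cap W)$. This set has weight at most $\lambda+k\le\Lambda$.
\end{proof}

\subsection{Adjacency labels}

\begin{theorem}\label{thm:labels}
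The $n$-vertex graphs of functionality at most $k$ and VC-dimension at most $d$ have labels of
$$(k\pi\log n)^{O(1)}\cdot 2^{2\sqrt{\log n\,\log(k+1)}}$$
bits, where $\pi=\min\{2^k,(k+1)^d\}$ and the implied constant is absolute. In particular, every class of bounded functionality has labels of $2^{O(\sqrt{\log n})}$ bits.
\end{theorem}

\begin{proof}
Put
\begin{equation}\label{eq:KL}
K=2^{\sqrt{\log n\,\log(k+1)}},\qquad L=\lfloor\log n/\log K\rfloor+1.
\end{equation}
Then $K^L>n$ and $(k+1)^L\le(k+1)K$. We first construct labels that are short on average with respect to a given probability distribution $\nu$ on $V$.

\medskip
{\it Step} 1: We build sets $S_i$ with $|S_i|\le n/K^i$ and, for each vertex $v$, sets $P_i(v)$ with $|P_i(v)|\le(k+1)^i$. We start from $S_0=V$ and $P_0(v)=\{v\}$, and stop as soon as $S_i=\emptyset$. Thus there are at most $L$ levels $i$ with $S_i\ne\emptyset$.

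At such a level, let $p_i(x)=\nu(\{v:x\in P_i(v)\})$ and $m=|S_i|/(K\Lambda)$. Define
$$w(x)=\frac m2\left(\frac{\mathbf 1_{S_i}(x)}{|S_i|}+\frac{p_i(x)}{(k+1)^i}\right).$$
The total weight is at most $m$. Lemma~\ref{lem:approx} gives an order $<_i$, a set $S_{i+1}$ with $|S_{i+1}|\le|S_i|/K$, and rules $\rho_{i,x}=(X_{i,x},f_{i,x})$ based in $S_{i+1}$. We let $P_{i+1}(v)$ be the union of $P_i(v)$ and all $X_{i,x}$ with $x\in P_i(v)$.

Call a pair $\{x,y\}$ with $x<_iy$ {\it exceptional} if $\rho_{i,x}(y)\ne A(x,y)$. Let $E_i(x)$ be the set of vertices of $S_i$ that form an exceptional pair with $x$. By Lemma~\ref{lem:approx}, the sum of $w(x)w(y)$ over all ordered exceptional pairs is at most $2\Lambda m$. Therefore,
\begin{equation}\label{eq:errors}
\sum_xp_i(x)|E_i(x)|\le\frac{4(k+1)^i|S_i|}{m^2}\cdot2\Lambda m=8(k+1)^iK\Lambda^2.
\end{equation}

\medskip
{\it Step} 2: For each level $i$ and each $x\in P_i(v)$, the label of $v$ records the name of $x$, its position in $<_i$, whether $x\in S_i$, the rule $\rho_{i,x}$ and the list $E_i(x)$. A rule takes $O(k\log n+k\pi)$ bits. By (\ref{eq:errors}), the $\nu$-average length of a label is at most some $s=(k\pi\log n)^{O(1)}K^2$ that does not depend on $\nu$.

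We claim that the labels of $u$ and $v$ determine $A(x,y)$ whenever $x\in P_i(u)$, $y\in P_i(v)$ and at least one of $x,y$ lies in $S_i$. For $i=0$ this gives $A(u,v)$. We use downward induction on $i$. If $x=y$, the value is 0, so by symmetry assume that $x<_iy$. Every $z\in X_{i,x}$ lies in $S_{i+1}\cap P_{i+1}(u)$, and $y\in P_{i+1}(v)$. Hence the values $A(z,y)$ are known by induction (at the last level there are none), and they determine $\rho_{i,x}(y)$. Since one of $x,y$ lies in $S_i$, one of the lists $E_i(x)$, $E_i(y)$ tells us whether this value must be flipped. Note that the decoder depends on neither $G$ nor $\nu$.

\medskip
{\it Step} 3: The graph $G$ has finitely many labellings of this form, and for every $\nu$ one of them has average length at most $s$. By the minimax theorem, there is a random labelling in which every vertex has expected length at most $s$. Two given vertices then both have length at most $4s$ with probability at least $1/2$. Hence there are $\lceil2\log n\rceil$ labellings such that each pair of vertices has this property in at least one of them. The final label of $v$ consists of those of its labels that have length at most $4s$, together with their indices. The decoder uses any index common to both vertices.
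\end{proof}

In a hereditary class the assumption on VC-dimension comes for free. The example in the next proof is used for bipartite graphs in \cite{Dvorak}.

\begin{lemma}\label{lem:vc}
A hereditary class of functionality $n^{o(1)}$ has bounded VC-dimension.
\end{lemma}

\begin{proof}
A hereditary class of unbounded VC-dimension contains all bipartite, all co-bipartite or all split graphs \cite{Lozin}. So for every prime $q$ it contains the incidence graph of the projective plane of order $q$, with each side made a clique or an independent set. Let $y$ be a vertex, say a line, and let $X$ be a set of fewer than $q$ other vertices. Call a point {\it free} if it is not in $X$ and lies on no line of $X$. All free points have the same trace on $X$. A line outside $X$ has at least $q+1-|X|\ge2$ free points. Hence there are free points both on $y$ and off $y$, and $y$ is not a function of $X$. The graph therefore has functionality at least $q=\Omega(\sqrt n)$.
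\end{proof}

\begin{cor}
Every hereditary class of functionality $n^{o(1)}$ has labels of $n^{o(1)}$ bits.
\end{cor}

\section{Graphs of small energy}
\label{sec:small}

In this section we show that small energy forces small functionality. We first pass from energy to the $\gamma_2$-norm, which behaves well under Boolean operations.

\subsection{Energy and the factorization norm}

\begin{lemma}\label{lem:norms}
For a hereditary class $\X$, the following are equivalent: the energy is $n^{1+o(1)}$; $\herdisc(A)$ is $n^{o(1)}$; $\gamma_2(A)$ is $n^{o(1)}$. If they hold, then $\X$ has bounded VC-dimension, and they also hold in every $\X^{(p)}$.
\end{lemma}

\begin{proof}
The last two conditions are equivalent by (G3), and $\|A\|_\tr\le n\gamma_2(A)$ by (G2). A $q\times q$ submatrix $B$ of $A$ is a submatrix of $A_H$ for an induced subgraph $H$ with at most $2q$ vertices. The inequality of arithmetic and geometric means gives
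$$|\det B|^{1/q}\le\|B\|_\tr/q\le\|A_H\|_\tr/q.$$
So the first condition implies the third by (G3).

If the VC-dimension is unbounded, then every $q\times q$ 0/1 matrix with distinct rows is a submatrix of $A_H$ for some $H\in\X$ with at most $2q$ vertices. The 0/1 form of a Hadamard matrix has $\gamma_2$-norm at least $(\sqrt q-1)/2$ by (G2), so the third condition fails.

For an $n$-vertex graph in $\X^{(p)}$, we may assume that each $G_i$ has at most $n$ vertices. Writing $f$ as a multilinear polynomial and correcting the diagonal, we see from (G1) that the $\gamma_2$-norm is $n^{o(1)}$.
\end{proof}

\subsection{A covering lemma}

The next lemma extracts combinatorial structure from a bound on $\gamma_2$. Step 2 of its proof adapts the idea of Arora, Barak and Steurer \cite{ABS} that a graph in which small sets expand has few large eigenvalues. The extremal choice made there is in the spirit of Erd\H os and Simonovits \cite{ES}.

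\begin{lemma}\label{lem:cover}
For every $d\ge1$ and $\delta\in(0,1)$ there is $\eta>0$ such that the following holds for all sufficiently large $n$. Let $\F$ be a family of subsets of an $n$-set $V$ with VC-dimension at most $d$ and $\gamma_2(\F)\le n^\eta$, and let $\tau\ge1$. Then there is $\HH\subseteq\F$ with $|\HH|\le n/\tau$ such that every member of $\F$ is covered by at most $n^\delta$ members of $\HH$ together with at most $\tau n^\delta$ points.
\end{lemma}

\begin{proof}
Put
$$\varepsilon=n^{-\delta/2},\qquad \alpha=\frac\delta{16},\qquad \theta=\frac\delta{12d},\qquad \ell=\Big\lceil\frac1{\alpha\theta}\Big\rceil,\qquad \eta=\frac\theta{8\ell}.$$
Choose $F_1,F_2,\ldots\in\F$ for as long as possible so that no $F_i$ has a cover of the required kind using the earlier sets. If at most $n/\tau$ sets are chosen, they form $\HH$. We therefore assume that $h=\lceil n/\tau\rceil\le n$ sets have been chosen, and derive a contradiction.

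\medskip
{\it Step} 1: We encode the chosen sets in a matrix. For each $i\le h$ there is $U_i\subseteq F_i$ with
$$|U_i|\ge\tau/\varepsilon\qquad\text{and}\qquad |U_i\cap F_j|\le\varepsilon|U_i|\ \text{ for all }j<i.$$
Indeed, start from $F_i$. While the current set has at least $\tau/\varepsilon$ points and some earlier $F_j$ contains more than an $\varepsilon$-fraction of it, remove $F_j$. This stops within $\varepsilon^{-1}\ln n+1\le n^\delta$ steps. At least $\tau/\varepsilon$ points remain, because $F_i$ has no cover of the required kind.

Let $\mu_i$ be the uniform distribution on $U_i$. Define
$$\kappa_v=\frac1\tau+\sum_{i\le h}\mu_i(v),\qquad B_{iv}=\frac{\mu_i(v)}{\sqrt{\kappa_v}}.$$
The non-negative $h\times n$ matrix $B$ has three properties.
\begin{itemize}
\item[(a)] $\|B\|\ge1/2$. Indeed, $\sum_{i,v}B_{iv}\sqrt{\kappa_v}=h$ and $\sum_v\kappa_v\le2h$.
\item[(b)] Row $i$ has squared length at most $\tau/|U_i|\le\varepsilon$.
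\item[(c)] If in each row $i$ we keep only the entries in a set $Y_i$ with $\mu_i(Y_i)\le\varepsilon$, then the resulting matrix has norm at most $\sqrt\varepsilon$. Indeed, for every vector $x$, the Cauchy--Schwarz inequality gives
$$\sum_v\frac1{\kappa_v}\Big(\sum_{i:\,v\in Y_i}x_i\mu_i(v)\Big)^2\le\sum_v\sum_{i:\,v\in Y_i}x_i^2\mu_i(v)\le\varepsilon\|x\|^2.$$
\end{itemize}

{\it Step} 2: We find a set of rows with few large singular values. Write $B_R$ for the submatrix formed by a non-empty set $R$ of rows. Choose $R$ maximizing $\|B_R\|/|R|^\alpha$, and put $\beta=\|B_R\|$. By (a),
\begin{equation}\label{eq:beta}
\beta\ge n^{-\alpha}/2.
\end{equation}
The matrix $M=B_RB_R^T/\beta^2$ is symmetric, has non-negative entries and has norm 1. Let $K=n^\theta$. By the choice of $R$, any set of at most $|R|/K$ rows of $B_R$ has norm at most $K^{-\alpha}\beta$. Hence $\|Mz\|\le K^{-\alpha}\|z\|$ whenever $z$ has at most $|R|/K$ non-zero entries.

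An arbitrary non-negative vector $z$ has at most $|R|/K$ entries exceeding $K\|z\|_1/|R|$. The squares of its other entries sum to at most $K\|z\|_1^2/|R|$. Consequently,
$$\|Mz\|\le K^{-\alpha}\|z\|+\sqrt{K/|R|}\;\|z\|_1.$$
We apply this to each column of $M^j$. The $\ell_1$-norms of these columns form the vector $M^j\mathbf 1$, whose length is at most $\sqrt{|R|}$. The triangle inequality now gives
$$\|M^{j+1}\|_F\le K^{-\alpha}\|M^j\|_F+\sqrt K.$$
Since $\|M^0\|_F\le\sqrt n$ and $K^{\alpha\ell}\ge n$, we obtain $\|M^\ell\|_F\le(\ell+1)\sqrt K$. On the other hand, $\|M^\ell\|_F^2=\sum(\sigma/\beta)^{4\ell}$, where $\sigma$ ranges over the singular values of $B_R$. So the number of singular values exceeding $\beta/(8n^\eta)$ is at most
$$(\ell+1)^2K(8n^\eta)^{4\ell}=O(n^{3\theta/2}),$$
which is at most $n^{2\theta}$ for large $n$. Splitting the singular value decomposition at this threshold, we get
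\begin{equation}\label{eq:split}
B_R=B'+B'',\qquad \|B'\|_F\le\beta n^\theta,\qquad \|B''\|\le\beta/(8n^\eta).
\end{equation}

\medskip
{\it Step} 3: We test $B_R$ against a sparse matrix built from $\F$. Take non-negative unit vectors $x,y$ with $x^TB_Ry=\beta$, and let $\mu$ be the probability measure on $V$ given by $\mu(v)=y_v^2$. Go through $R$ in increasing order. If some earlier centre $j$ satisfies $\mu(F_i\sd F_j)\le n^{-3\theta}$, put $c(i)=j$. Otherwise, declare $i$ a {\it centre} and put $c(i)=i$. By (V2), there are at most $(30n^{3\theta})^d=30^dn^{\delta/4}$ centres. For $i\in R$ and $v\in V$, define
$$Z_{iv}=x_i\big(\mathbf 1_{F_i}(v)-\mathbf 1_{F_{c(i)}}(v)\big)y_v.$$
Then $\|Z\|_F\le n^{-3\theta/2}$, and $\|Z\|_\tr\le2n^\eta$ by (G1) and (G2). Using (\ref{eq:split}), for large $n$ we have
$$\langle Z,B_R\rangle\le\|Z\|_F\|B'\|_F+\|Z\|_\tr\|B''\|\le\beta n^{-\theta/2}+\beta/4\le\beta/2.$$

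Row $i$ of $B$ is supported in $F_i$. Hence $\langle Z,B_R\rangle=\beta-x^TB^*y$, where $B^*$ keeps in row $i$ of $B_R$ only the entries in $F_{c(i)}$. It follows that $\|B^*\|\ge\beta/2$. However, if $i$ is not a centre, then $c(i)<i$ and $\mu_i(F_{c(i)})\le\varepsilon$. Applying (c) to these rows and (b) to the centres, we get
$$\|B^*\|\le\sqrt\varepsilon+\sqrt{30^dn^{\delta/4}\varepsilon}=O(n^{-\delta/8}).$$
For large $n$ this contradicts (\ref{eq:beta}), since $\alpha=\delta/16$.
\end{proof}

\subsection{Finding a vertex of small functionality}

We now approximate a vertex by a similar vertex, cover the errors by a few smaller sets, and repeat inside each of these sets. The covering sets are few enough that some vertex takes no part in defining them.

\begin{theorem}\label{thm:energy}
Every hereditary class of energy $n^{1+o(1)}$ has functionality $n^{o(1)}$.
\end{theorem}

\begin{proof}
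By Lemma~\ref{lem:norms}, $\gamma_2(A)$ is $n^{o(1)}$ in the class and the VC-dimension is at most some $d\ge1$. Fix $0<\delta<1/d$. Since the class is hereditary and $\delta$ is arbitrary, it suffices to find, in each sufficiently large graph $G$ of the class, a vertex that is a function of $O(n^{(d+1)\delta})$ others. Put
$$K=n^\delta,\qquad L=\lfloor1/\delta\rfloor+1,\qquad t=n^{\delta/L},\qquad g=2L+(30K)^d,\qquad \tau=4Lg.$$

A {\it $j$-cell} is an intersection of $j$ sets of the form $N(a)\sd N(b)$; the only 0-cell is $V$. Membership of $v$ in a $j$-cell is determined by the trace of $v$ on its at most $2j$ defining vertices. For $j\le L$, the family of all $j$-cells has bounded VC-dimension by (V1). Its $\gamma_2$-norm is $n^{o(1)}$ by (G1), because the indicator of $N(a)\sd N(b)$ is $(A(a,\cdot)-A(b,\cdot))^2$. So Lemma~\ref{lem:cover}, with $\delta/L$ in place of $\delta$, applies to any family of $j$-cells.

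We define families $\HH_0,\ldots,\HH_L$, where $\HH_j$ consists of $j$-cells of size at most $n/K^j$. Let $\HH_0=\{V\}$. Suppose that $\HH_j$ is defined and $j<L$. For $H\in\HH_j$, (V2) gives a set $C_H$ of at most $(30K)^d$ vertices such that every $u\in V$ has some $c_H(u)\in C_H$ for which
$$F_{H,u}=H\cap\big(N(u)\sd N(c_H(u))\big)$$
has size at most $|H|/K$. Let $\HH_{j+1}$ be obtained by applying Lemma~\ref{lem:cover} to the family of all these sets $F_{H,u}$. Then $|\HH_{j+1}|\le n/\tau$, and each $F_{H,u}$ is covered by at most $t$ members of $\HH_{j+1}$ and at most $\tau t$ points. Since $K^L>n$, the members of $\HH_L$ are empty.

Fix defining vertices for every cell in these families. The defining vertices and the sets $C_H$ together contain at most $(1+Ln/\tau)g=g+n/4<n$ vertices. Let $u$ be a vertex outside all of them. Put
$$q_L=0,\qquad q_j=1+\tau t+t(2L+q_{j+1}).$$
We claim that each $H\in\HH_j$ has a set $Y_H\subseteq V\setminus\{u\}$ of size at most $q_j$ such that, for $v\in H\setminus(Y_H\cup\{u\})$, the trace of $v$ on $Y_H$ determines $A(u,v)$.

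This is trivial for $j=L$. For $j<L$, consider the cover of $F_{H,u}$. Let $Y_H$ consist of $c_H(u)$, the points of the cover other than $u$, and, for every cell $H'$ of the cover, its defining vertices and the set $Y_{H'}$. Let $v\in H\setminus(Y_H\cup\{u\})$. Its trace on $Y_H$ tells us which cells of the cover contain it. If some $H'$ does, then the trace on $Y_{H'}$ determines $A(u,v)$. If none does, then $v\notin F_{H,u}$, so $A(u,v)=A(c_H(u),v)$. This proves the claim.

Taking $H=V$, we conclude that $u$ is a function of at most
$$q_0\le L(1+\tau+2L)t^L=O(n^{(d+1)\delta})$$
vertices.
\end{proof}

Open problem 6 of \cite{AAL} asks whether intersection graphs of axis-parallel boxes in a fixed dimension have bounded functionality. The answer is negative from dimension 3 on \cite{boxes}, but the growth is always slow.

\begin{cor}
For every fixed $p$, intersection graphs of axis-parallel boxes in $\mathbb R^p$ have functionality $n^{o(1)}$.
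\end{cor}

\begin{proof}
The relation ``lies entirely to the left of'' on $n$ intervals is obtained from a triangular all-ones matrix of order $O(n)$ by deleting and repeating rows and columns. That matrix has $\gamma_2$-norm $O(\log n)$ \cite{MNT}, and hence so do interval graphs. Box graphs lie in $\X^{(p)}$, where $\X$ is the class of interval graphs. Now apply Lemma~\ref{lem:norms} and Theorem~\ref{thm:energy}.
\end{proof}

\section{Graphs of large energy}
\label{sec:large}

We now show that large energy in $\X$ forces large functionality in $\X^{(2)}$. We argue in the contrapositive: from small functionality in $\X^{(2)}$ we derive a decomposition into few blocky matrices.

\subsection{Choosing where the functional vertex lies}

The definition of functionality gives no control over which vertex is a function of the others. We gain this control by superimposing a bipartite piece of the graph on its mirror image. This is the only place where $\X^{(2)}$ is needed.

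\begin{lemma}\label{lem:side}
Let $G\in\X$ have VC-dimension at most $d$, and suppose that all graphs in $\X^{(2)}$ with at most $2n$ vertices have functionality at most $k$. Put $\Gamma_0=\lceil8(k+2)^{d+1}\ln(n+1)\rceil$ and $\Gamma=5\Gamma_0\log n$. Then for every non-empty $C\subseteq V$ there is a set $S$ with $|S|\le\Gamma|C|$ such that every row of $A$ agrees on $C$ with a $k$-rule based in $S$.
\end{lemma}

\begin{proof}
Say that $Y$ {\it serves} $u$ if $A(u,\cdot)$ agrees on $C$ with a $k$-rule based in $Y$. Every set serves its own elements.

\medskip
{\it Step} 1: We show that if $R\subseteq V\setminus C$ and $|R|\ge\Gamma_0|C|$, then some $u\in R$ is served by $(R\cup C)\setminus\{u\}$.

For every $Y\subseteq V$ with $|Y|\le k+1$, use (V1) to fix a set $R_Y\subseteq R$ of at least $|R|/(k+2)^d$ vertices with a common trace on $Y$. Let $\phi:R\to C$ be a uniformly random map. For $c\in C$, the expected size of $R_Y\cap\phi^{-1}(c)$ is at least $8(k+2)\ln(n+1)$. This size is therefore at most $k$ with probability at most $(n+1)^{-(k+2)}$. There are fewer than $(n+1)^{k+2}$ pairs $(Y,c)$, so we can fix $\phi$ for which all these sets have more than $k$ elements.

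Define a graph $H\in\X^{(2)}$ on $R\times\{1,2\}$ by
$$\phi_1(z,1)=\phi_2(z,2)=z,\qquad\phi_1(z,2)=\phi_2(z,1)=\phi(z),$$
$$A_H(a,b)=A(\phi_1a,\phi_1b)+A(\phi_2a,\phi_2b)\pmod 2.$$
Some vertex $y$ of $H$ is a function of a set $X$ of at most $k$ others. Exchanging the two copies of $R$ is an automorphism of $H$, so we may assume that $y=(u,1)$. Let $Y=\phi_2(X\cup\{y\})$. For each $c\in C$, choose $z_c\in R_Y\cap\phi^{-1}(c)$ with $(z_c,2)\notin X$. For every $a\in X\cup\{y\}$ we have
$$A_H(a,(z_c,2))=A(\phi_1a,c)+A(\phi_2a,z_c)\pmod2,$$
and the last term does not depend on $c$. Hence, for $c\in C$, the value $A(u,c)$ is determined by the trace of $c$ on $\phi_1(X)$. This set is contained in $(R\cup C)\setminus\{u\}$.

\medskip
{\it Step} 2: Put $h=\Gamma_0|C|$. Start from $S=C$, and let $U$ be the set of vertices not served by $S$. Suppose that $|U|\ge2h$. Applying Step 1 repeatedly, we see that every $2h$-subset $R$ of $U$ contains at least $h$ vertices $u$ served by $(R\cup C)\setminus\{u\}$. Choose $R$ and then $u\in R$ uniformly at random. Given $R_0=R\setminus\{u\}$, the vertex $u$ is uniform in $U\setminus R_0$. So for some $R_0$ the set $R_0\cup C$ serves at least half of $U$, and we add $R_0$ to $S$. After at most $\log n$ rounds we have $|U|<2h$, and we add $U$ to $S$. In total, $|S|\le|C|+2h(\log n+1)\le\Gamma|C|$.
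\end{proof}

\subsection{Decomposition into blocky matrices}

The {\it atoms} of a collection of sets are the classes of points that lie in exactly the same sets of the collection. In the next lemma, repeated members of $\D$ are counted with multiplicity.

\begin{lemma}\label{lem:blocky}
Let $M$ be a 0/1 matrix with at most $n$ columns, $\D$ a family of sets of columns, and $P$ a positive integer. Suppose that
\begin{itemize}
\item every column lies in at most $P$ members of $\D$,
\item any $q$ members of $\D$ have at most $(qP+1)^d$ atoms,
\item every row is a function of the indicators of a list of at most $P$ members of $\D$.
\end{itemize}
If $K>1$ and $L$ is an integer with $K^L>n$, then $\block(M)\le2L(2P^2)^L(P^2K+1)^d$.
\end{lemma}

\begin{proof}
Put $T=(P^2K+1)^d$ and $b_j=j(2P^2)^jT$. We prove a more general statement by induction on $j$. Let $U$ be a set of fewer than $K^j$ columns, and let $a$ be a positive integer. Let $M$ be an integer matrix on these columns, with entries in $[-a,a]$, that satisfies the third condition. Then $M$ is the difference of two sums, each of at most $ab_j$ blocky matrices.

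There is nothing to prove if $U$ is empty, which covers $j=0$. Otherwise call $D\in\D$ {\it heavy} if $|D\cap U|\ge|U|/K$, and {\it light} if not. There are at most $PK$ heavy sets, so they have at most $T$ atoms. Extend the function of each row by 0 to the inputs that do not occur. Let $M_0$ be obtained by substituting 0 for the indicators of all light sets. Each row of $M_0$ is constant on each atom of the heavy sets. Hence $M_0$ is the difference of two sums, each of at most $aT$ all-ones rectangles.

For a light set $D$, let $M_D(u,v)=M(u,v)-M_0(u,v)$ if $D$ is the first light set on the list of $u$ that contains $v$, and let $M_D(u,v)=0$ otherwise. Then $M=M_0+\sum_DM_D$. The matrix $M_D$ is supported on the rectangle formed by the rows listing $D$ and the columns in $D\cap U$. There are fewer than $K^{j-1}$ such columns, the entries lie in $[-2a,2a]$, and the rows are functions of the same lists as before. So the induction hypothesis applies to $M_D$.

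Every row and every column belongs to at most $P$ of these rectangles. Number the rectangles at each row, and separately at each column. For $i,i'\le P$, restrict every $M_D$ to the rows at which $D$ has number $i$ and the columns at which it has number $i'$. For fixed $i,i'$ these restrictions share no rows and no columns, so their blocky matrices can be merged term by term. Thus each of the two sums for $M$ needs at most $aT+P^2\cdot2ab_{j-1}\le ab_j$ terms.
\end{proof}

\begin{theorem}\label{thm:block}
If $\X^{(2)}$ has functionality $n^{o(1)}$, then $\block(A)$ is $n^{o(1)}$ in $\X$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:vc}, the VC-dimension in $\X\subseteq\X^{(2)}$ is at most some $d\ge1$. Let $G\in\X$. Then Lemma~\ref{lem:side} applies with some $k\ge1$ that is $n^{o(1)}$. Let $r$ be as in (\ref{eq:count}), and write $K_0,L_0$ for the numbers in (\ref{eq:KL}). All of $r$, $\Gamma$, $K_0$, $L_0$ and $(k+1)^{L_0}$ are $n^{o(1)}$.

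Fix a non-empty set $V'\subseteq V$ of columns. Starting from $S_0=V$, we construct sets $S_i$ with $|S_i|\le n/K_0^i$ and, for $u\in S_i$, $k$-rules $\rho_{i,u}$ based in $S_{i+1}$. The error sets
$$D_{i,u}=\{v\in V':\rho_{i,u}(v)\ne A(u,v)\}$$
will satisfy
\begin{equation}\label{eq:load}
\sum_{u\in S_i}|D_{i,u}|\le2rK_0\Gamma\,|V'|.
\end{equation}
Let $m=\lfloor|S_i|/(K_0\Gamma)\rfloor$. If $m=0$, take $S_{i+1}=\emptyset$ and the zero rules, and stop. Otherwise, let $C$ consist of $m$ independent uniform samples from $V'$. A subset of $V'$ of size at least $r|V'|/m$ is missed with probability at most $e^{-r}$. By (\ref{eq:count}), we can therefore choose $C$ so that any row and any $k$-rule that agree on $C$ differ on fewer than $r|V'|/m$ points of $V'$. Lemma~\ref{lem:side} now supplies the set $S_{i+1}$ and the rules, and (\ref{eq:load}) holds.

Let $\D$ be the family of all sets $D_{i,u}$. There are at most $L_0$ levels. Unwinding the rules shows that, on $V'$, every row of $A$ is a function of at most $(k+1)^{L_0}$ members of $\D$. Membership in any $q$ of them is determined by the trace on at most $q(k+1)$ vertices, so they have at most $(q(k+1)+1)^d$ atoms in $V'$. By (\ref{eq:load}), at least half of the points of $V'$ lie in at most $4rK_0\Gamma L_0$ members of $\D$.

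The columns of $A$ indexed by these points therefore satisfy the conditions of Lemma~\ref{lem:blocky} with $P=n^{o(1)}$, uniformly in $V'$. Take $K=n^\delta$ and $L=\lfloor1/\delta\rfloor+1$ for a fixed $\delta>0$. Then these columns form a signed sum of $n^{d\delta+o(1)}$ blocky matrices. We start from $V'=V$ and repeat on the remaining columns, at most $\log n+1$ times in all. This gives $\block(A)\le n^{d\delta+o(1)}$ for every $\delta>0$.
\end{proof}

We can now put the results of the last two sections together.

\begin{theorem}\label{thm:main}
For a hereditary class $\X$, the following are equivalent:
\begin{itemize}
\item[(1)] $\X^{(2)}$ has functionality $n^{o(1)}$,
\item[(2)] $\X^{(p)}$ has functionality $n^{o(1)}$ for every $p$,
\item[(3)] the energy is $n^{1+o(1)}$ in $\X$,
\item[(4)] $\herdisc(A)$ is $n^{o(1)}$ in $\X$,
\item[(5)] $\gamma_2(A)$ is $n^{o(1)}$ in $\X$,
\item[(6)] $\block(A)$ is $n^{o(1)}$ in $\X$.
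\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:norms}, conditions (3), (4) and (5) are equivalent and pass to every $\X^{(p)}$. They imply (2) by Theorem~\ref{thm:energy}, and (2) contains (1). Theorem~\ref{thm:block} shows that (1) implies (6). Finally, (6) implies (5) by (G1).
\end{proof}

\section{Concluding remarks and open problems}
\label{sec:conclusion}

We have shown that small functionality gives labels of subpolynomial size, and that for Boolean combinations it is equivalent to almost linear energy. Both results leave something to be done.

\subsection{The size of labels}

Theorem~\ref{thm:labels} does not give labels of $O(\log n)$ bits, and we have no matching lower bound. Its exponent arises by balancing the $K$ exceptions stored at each level against a branching factor of $k+1$ over $\log n/\log K$ levels. A substantially better bound would have to avoid this branching.

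\begin{problem}
Does every class of bounded functionality have labels of $(\log n)^{O(1)}$ bits?
\end{problem}

\subsection{Functionality and energy}

Theorem~\ref{thm:energy} concerns the class itself, whereas our converse uses combinations of two graphs. We do not know whether they are necessary, even when the functionality is bounded.

\begin{problem}
Does every hereditary class of functionality $n^{o(1)}$ have energy $n^{1+o(1)}$?
\end{problem}

Our arguments also lose too much to work on the polylogarithmic scale.

\begin{problem}
Does energy $n(\log n)^{O(1)}$ in a hereditary class imply functionality $(\log n)^{O(1)}$?
\end{problem}

\end{document}
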